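\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Example}{Example}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\re}{\mathop{\rm Re}\nolimits}

\title[Operators with real characteristics]{Keller-Osserman estimates and critical exponents for higher order operators with real characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The critical exponents given by the nonlinear capacity method depend only on the order of the operator. We find the larger thresholds that appear when the operator has real characteristics.

For the inequality $P(\partial)u\ge g(|u|)$ in $\R^n$ of order $m$, $n\ge 2m+2$, a sign change of the symbol raises the Liouville exponent from $n/(n-m)$ to $(n-1)/(n-1-m)$, and this is sharp.

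For the dispersive equation $iu_t=A(D)u+\lambda|u|^p$ of order $m\le n+2$, the threshold for blow-up of small solutions is the root of $(np-2)(p-1)=2m$. For the Schr\"odinger equation this is the Strauss exponent, and blow-up also occurs at the threshold if $n\le5$. This includes $iu_t+\Delta u=|u|^2$ in $\R^3$.
\end{abstract}

\maketitle

\section{Introduction}

The first problem of this paper is the inequality
\begin{equation}
P(\partial)u\ge g(|u|)\quad\mbox{in }\R^n.
\label{1.1}
\end{equation}
Here $n\ge3$, $P\not\equiv0$ is a real homogeneous polynomial of degree $m\ge2$, and $g:[0,\infty)\to[0,\infty)$ is convex, non-decreasing, and positive on $(0,\infty)$. By a global weak solution we mean a real function $u$ such that $u,\,g(|u|)\in L^1_{loc}(\R^n)$ and
\begin{equation}
(-1)^m\int u\,P(\partial)\varphi\,dx\ge\int g(|u|)\varphi\,dx,
\qquad 0\le\varphi\in C_0^\infty(\R^n).
\label{1.2}
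\end{equation}
It is called trivial if $u=0$ almost everywhere.

The second is the Cauchy problem
\begin{equation}
iu_t=A(D)u+\lambda|u|^p\quad\mbox{in }(0,\infty)\times\R^n,
\qquad u(0,\cdot)=\varepsilon f.
\label{1.3}
\end{equation}
Here $n\ge1$, $D=-i\partial_x$, $\lambda\in{\mathbb C}\setminus\{0\}$, and $A$ is a real homogeneous polynomial of degree $m\ge2$ with $\det A''(\xi)\ne0$ for $\xi\ne0$. The model is $A(D)=(-\Delta)^{m/2}$ with even $m$. For $1<p<1+2m/n$ and $f\in L^2$, this problem has a unique maximal $L^2$-solution (see Section~\ref{S4}). It is either global or blows up, in the sense that its $L^2$-norm tends to infinity in finite time.

We write $B_R^x$ for the ball of radius $R$ centered at $x$, $B_R=B_R^0$, and $q'=q/(q-1)$.

The theorem of Keller and Osserman~\cite{Keller,Osserman} was carried over to inequalities of arbitrary order by Kon'kov and Shishkov~\cite{KS}. They assume that
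\begin{equation}
\int_1^\infty g^{-1/m}(\zeta)\zeta^{1/m-1}\,d\zeta<\infty
\label{1.4}
\end{equation}
and impose a condition at zero which, for $g(\zeta)=\zeta^q$ and $n>m$, reads $q\le n/(n-m)$. This is the exponent of the nonlinear capacity method of Mitidieri and Pohozaev~\cite{MP}. For~\eqref{1.3} the same method gives $1+m/n$; see~\cite{GMP,IW}. The exponent $n/(n-m)$ is attained by elliptic operators, so it cannot be improved for all operators at once. This leaves open what the threshold is for a given non-elliptic operator.

For the wave equation, the capacity method yields Kato's exponent~\cite{Kato,PV}, whereas the true threshold for compactly supported data is the larger Strauss exponent~\cite{John,Glassey,Sideris,YZ,Zhou}. The blow-up proofs rely on the finite speed of propagation.

For the Schr\"odinger equation, small rapidly decaying data give global solutions above the Strauss exponent~\cite{Strauss}. Ikeda and Wakasugi~\cite{IW} proved blow-up for $p\le1+2/n$ under a sign condition on $\int f$. Ikeda and Inui~\cite{II} reached larger $p$ with slowly decaying data. Between the two exponents, the closest result we know is due to Miyazaki and Sobajima~\cite{MS}, who rule out scattering in a weighted space. For the nonlinearity $|u|^2$ in $\R^3$, Ginibre and Hayashi~\cite{GH} proved almost global existence. To our knowledge, it has remained open whether small rapidly decaying data blow up in this range.

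We determine the threshold for~\eqref{1.3}, and for a large class of inequalities~\eqref{1.1}. A Keller-Osserman estimate bounds the integral of the nonlinearity from above, and a wave travelling along the real characteristics bounds it from below. Such a comparison is familiar for the wave equation~\cite{Sideris,YZ,ISW}. Here the Keller-Osserman estimate also does the work otherwise done by compact support or by a scattering assumption.

\section{Main results}

For $n\ge2m+1$ put
$$
q_*=\frac{n-1}{n-1-m}.
$$
For $n=2m-1$ and $n=2m$, let $q_*>1$ be the root of
$$
((n-2)q+2)(q-1)=2mq.
$$
In all these cases $q_*>n/(n-m)$. Moreover, $q_*-2$ has the same sign as $2m+1-n$.

\begin{Theorem}\label{T1}
Let $n\ge2m-1$, and let the set of real zeros of $P$ have dimension $n-1$. Suppose that~\eqref{1.4} holds and
\begin{equation}
\liminf_{\zeta\to+0}\zeta^{-q}g(\zeta)>0,
\label{2.1}
\end{equation}
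where $q=q_*$ if $n\ne2m+1$, and $q$ is any number less than $2$ if $n=2m+1$. Then~\eqref{1.1} has no non-trivial global weak solutions.
\end{Theorem}

The hypothesis on $P$ holds whenever $P$ changes sign, in particular for every operator of odd order. No curvature condition is imposed, and multiple characteristics are allowed.

\begin{Theorem}\label{T2}
Let $n\ge2m+2$ and $g(\zeta)=\zeta^q$ with $q>1$. Suppose that $P$ changes sign and that its restriction to some hyperplane through the origin vanishes only at the origin. Then~\eqref{1.1} has a non-trivial global weak solution if and only if
$$
q>\frac{n-1}{n-1-m}.
$$
\end{Theorem}

We now turn to~\eqref{1.3}. Let $p_*>1$ be the root of
$$
(np-2)(p-1)=2m.
$$
We always have $p_*<1+2m/n$, and $p_*>1+m/n$ exactly when $m<n+2$. For $m=2$, the number $p_*$ is the Strauss exponent.

\begin{Theorem}\label{T3}
Let $m\le n+2$ and $1<p<p_*$. Then for every non-zero $f\in L^1(\R^n)\cap L^2(\R^n)$ there is $\varepsilon_0>0$ such that the solution of~\eqref{1.3} blows up whenever $0<\varepsilon<\varepsilon_0$.
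\end{Theorem}

\begin{Theorem}\label{T4}
If $A(D)=-\Delta$ and $n\le5$, the conclusion of Theorem~$\ref{T3}$ also holds for $p=p_*$.
\end{Theorem}

\begin{Theorem}\label{T5}
Let $\max\{p_*,1+m/n\}<p<1+2m/n$, and let $f$ be a Schwartz function. Then the solution of~\eqref{1.3} is global for all sufficiently small $\varepsilon$.
\end{Theorem}

Theorems~\ref{T1} and~\ref{T2} are proved in Section~\ref{S3}, and Theorems~\ref{T3}--\ref{T5} in Section~\ref{S4}. For $m=2$, Theorem~\ref{T5} is due to Strauss~\cite{Strauss}, and our proof adapts his.

\begin{Corollary}
Let $f\ne0$ be any Schwartz function on $\R^3$. For all small $\varepsilon>0$, the solution of
$$
iu_t+\Delta u=|u|^2,\qquad u(0,\cdot)=\varepsilon f,
$$
blows up in finite time.
\end{Corollary}

\begin{Example}
Consider $u_{tt}-\Delta u\ge|u|^q$, $q>1$, in all of $\R^{1+d}$. The capacity exponent is $(d+1)/(d-1)$. By Theorem~\ref{T1}, there are no non-trivial solutions if
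$$
q\le\frac{3+\sqrt{17}}2\ \ (d=2),\qquad
q\le1+\sqrt2\ \ (d=3),\qquad
q\le\frac d{d-2}\ \ (d\ge5).
$$
All three ranges are exact. For $d=2,3$ this follows from the small global solutions of~\cite{Glassey,John}, and for $d\ge5$ from Theorem~\ref{T2}. The same theorem gives the threshold $d/(d-2k)$ for a product of $k$ wave operators with distinct speeds when $d\ge4k+1$.
\end{Example}

\begin{Example}
For $iu_t=\Delta^2u+\lambda|u|^p$ in $\R^5$, the capacity exponent is $9/5$. By Theorems~\ref{T3} and~\ref{T5}, the actual threshold is $2$.
\end{Example}

\begin{Remark}
We do not decide the endpoint $q=2$ for $n=2m+1$, or the endpoint $p=p_*$ outside the scope of Theorem~\ref{T4}. We do not claim that $q_*$ is exact for $n\le2m$, except for the wave operator. It cannot be exact for every $P$, as Lemma~\ref{L3.2} shows.
\end{Remark}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}\label{S3}

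Until the proof of Theorem~\ref{T2}, the hypotheses of Theorem~\ref{T1} are in force and $u$ is a global weak solution of~\eqref{1.1}. Positive constants $C$ and $c$ do not depend on the parameters $R$ and $k$.

Condition~\eqref{2.1} persists when $q$ is increased, so for $n=2m+1$ we may take $n/(n-m)<q<2$. Put $\beta=n-mq'$. One of the following cases then occurs:
\begin{enumerate}
\item[(A)] $n\ge2m+1$, $q<2$, and $0<\beta\le1$;
\item[(B)] $n\le2m$, $q>2$, and $\beta=1-(n-2)(q/2-1)\in(0,1)$.
\end{enumerate}

\begin{Lemma}\label{L3.1}
We have $\sup_x\int_{B_1^x}|u|<\infty$ and
\begin{equation}
\int_{B_R}g(|u|)\,dx\le CR^\beta,\qquad R\ge1.
\label{3.1}
\end{equation}
\end{Lemma}

\begin{proof}
Let $G(t)=\int_t^\infty g^{-1/m}(\zeta)\zeta^{1/m-1}\,d\zeta$. It is proved in~\cite{KS} that, under~\eqref{1.4}, the existence of a solution implies $G(+0)=\infty$, and that every solution satisfies
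$$
\int_{B_R}|u|\le CR^nG^{-1}(cR),\qquad
\int_{B_R}g(|u|)\le CR^{n-m}G^{-1}(cR)
$$
for all $R>0$, with constants depending only on $P$. The first estimate applies to all translates of $u$. By~\eqref{2.1}, $G(t)\le Ct^{-(q-1)/m}$ for $t\le1$. Hence the second estimate gives~\eqref{3.1}.
\end{proof}

\begin{Lemma}\label{L3.2}
If $P$ has a real linear factor, then $u$ is trivial.
\end{Lemma}

\begin{proof}
After a linear change of variables, $P(\partial)=\partial_nQ(\partial)$. Put $Z_{\rho,R}=\{|x'|<\rho,\ |x_n|<R\}$, where $x=(x',x_n)$. Taking a product of cut-off functions of $x'/\rho$ and $x_n/R$ in~\eqref{1.2}, we get
$$
\int_{Z_{\rho,R}}g(|u|)\le\frac{C(\rho)}R\int_{Z_{2\rho,2R}}|u|,\qquad R\ge1.
$$
By the first assertion of Lemma~\ref{L3.1}, the right-hand side is bounded in $R$. Thus $g(|u|)$ is integrable over every cylinder $\{|x'|<\rho\}$. By Jensen's inequality, the mean of $|u|$ over $Z_{2\rho,2R}$ then tends to zero as $R\to\infty$. So the right-hand side tends to zero.
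\end{proof}

This proof uses only~\eqref{1.4}, with no condition at zero. From now on we assume that $P$ has no real linear factor.

After a permutation of coordinates, the algebraic set $\{P=0\}\cap\{\xi_1=1\}$ has dimension $n-2$ and contains a smooth graph
$$
\omega(y)=(1,y,h(y)),
$$
where $y$ runs over a ball in $\R^{n-2}$. The function $h$ is not affine, since otherwise $P$ would vanish on a hyperplane. Rotating $y$ and shrinking the ball, we may assume that $|\partial_{y_1}^2h|\ge c$. Fix a non-zero function $\chi\ge0$ of class $C_0^\infty$ in this ball.

For $0<\gamma\le1$ define
$$
\varphi_\gamma(x)=\re\int_0^\infty\!\!\int s^{\gamma-1}e^{-s}e^{isx\cdot\omega(y)}\chi(y)\,dy\,ds
=\Gamma(\gamma)\int\re\,(1-ix\cdot\omega(y))^{-\gamma}\chi(y)\,dy.
$$
This function is smooth and positive, and $P(\partial)\varphi_\gamma=0$. If $\gamma<1$, then
\begin{equation}
\varphi_\gamma(x)\ge c(1+|x|)^{-\gamma}.
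\label{3.2}
\end{equation}
For each $\theta\ne0$ the set $\{y:\theta\cdot\omega(y)=0\}$ has measure zero. Dominated convergence along sequences with $x/|x|\to\theta$ therefore shows that
\begin{equation}
\nabla^j\varphi_\gamma(x)\to0\quad\mbox{as }|x|\to\infty,\qquad j=0,1,\ldots
\label{3.3}
\end{equation}

In case (A), fix $\kappa$ with $\max\{1/2-1/q,\,-1/q'\}<\kappa<0$. In case (B), put $\kappa=(n-2)(1/2-1/q)$. Write $x=(x',t)$ with $x'\in\R^{n-1}$.

\begin{Lemma}\label{L3.3}
Let $b$ be smooth and supported in $[1/2,2]\times{\rm supp}\,\chi$, and let
$$
\psi(x)=\iint b(s,y)e^{isx\cdot\omega(y)}\,dy\,ds.
$$
Then, for some $N=N(n)$,
$$
\|\psi(\cdot,t)\|_{L^{q'}(\R^{n-1})}\le C\|b\|_{C^N}(1+|t|)^\kappa.
$$
\end{Lemma}

\begin{proof}
Let $\|b\|_{C^N}\le1$. The substitution $\xi=s(1,y)$ and Plancherel's theorem give $\|\psi(\cdot,t)\|_2\le C$. Van der Corput's lemma in the variable $y_1$ gives $\|\psi(\cdot,t)\|_\infty\le C(1+|t|)^{-1/2}$. H\"older's inequality now settles case (A).

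In case (B) it suffices, again by H\"older's inequality, to prove that
$$
\|\psi(\cdot,t)\|_1\le C(1+|t|)^{(n-2)/2}.
$$
We use the decomposition of Seeger, Sogge, and Stein~\cite{SSS}. Put $\tau=(1+|t|)^{-1/2}$. Split $b$ by a smooth partition of unity in $y$ into $O(\tau^{2-n})$ pieces of diameter $O(\tau)$. In a piece containing $y_0$, substitute $y=y_0+\tau z$. The function
$$
t\,[h(y_0+\tau z)-h(y_0)-\tau\nabla h(y_0)\cdot z]
$$
has bounded derivatives in $z$. Hence this piece of $\psi$ equals
$$
\tau^{n-2}\iint B(s,z)e^{is(X_1+X''\cdot z)}\,dz\,ds,
$$
where $B$ is bounded in $C^N$, $X_1=x\cdot\omega(y_0)$, and $X''=\tau((x_2,\ldots,x_{n-1})+t\nabla h(y_0))$. The double integral is $O((1+|X|)^{-n})$, and $dx'=\tau^{2-n}\,dX$. So each piece has $L^1$-norm $O(1)$.
\end{proof}

Put $\varphi_{\gamma,R}(x)=R^\gamma\varphi_\gamma(Rx)$, and denote the norm of $W^{m-1,q'}(B_2)$ by $\|\cdot\|$.

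\begin{Lemma}\label{L3.4}
In case {\rm(A)}, $\varphi_{\beta,R}$ converges in this norm as $R\to\infty$. In case {\rm(B)}, for $R\ge2$ and $\beta<\gamma<1$,
$$
\|\varphi_{\beta,R}\|\le C(\ln R)^{1/q'},\qquad
\|\varphi_{\gamma,R}\|\le CR^{\gamma-\beta}.
$$
\end{Lemma}

\begin{proof}
The function $\varphi_{\gamma,R}$ is given by the same integral as $\varphi_\gamma$ with $e^{-s}$ replaced by $e^{-s/R}$. A dyadic partition of unity in $s$ gives $\varphi_{\gamma,R}=\re\sum_{k\ge0}w_k$. Here $w_0$ corresponds to $s\le2$, and
$$
w_k(x)=2^{k\gamma}\iint s^{\gamma-1}e^{-2^ks/R}\eta(s)\chi(y)e^{i2^ksx\cdot\omega(y)}\,dy\,ds,\qquad k\ge1,
$$
with $\eta$ smooth and supported in $[1/2,2]$. Each $w_k$, $k\ge0$, converges in $C^m(\overline{B_2})$ as $R\to\infty$.

Let $\Pi=\R^{n-1}\times(-2,2)$. Since $\kappa q'>-1$, Lemma~\ref{L3.3} yields, for $k\ge1$ and $|\alpha|\le m-1$,
\begin{align*}
\|\partial^\alpha w_k\|_{L^{q'}(\Pi)}
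&\le C2^{k(\gamma+m-1-(n-1)/q'+\kappa)}e^{-2^k/(4R)}\\
&=C2^{k(\gamma-\beta+\delta)}e^{-2^k/(4R)},
\qquad\delta=\frac{\beta-1}q+\kappa.
\end{align*}

In case (A) we have $\delta<0$. For $\gamma=\beta$ the series is thus dominated uniformly in $R$, which proves the convergence.

In case (B) we have $\delta=0$, and summation gives the estimate for $\gamma>\beta$. For $\gamma=\beta$, observe that the spectrum of $w_k(\cdot,t)$ lies in $\{c2^k\le|\xi|\le C2^k\}$. Functions $F_k$ with such spectra satisfy
$$
\Big\|\sum F_k\Big\|_r^r\le C\sum\|F_k\|_r^r,\qquad1\le r\le2,
$$
by interpolation between $r=1$ and $r=2$. Apply this with $r=q'$ for each $t$ and integrate in $t$. We obtain
$$
\|\varphi_{\beta,R}\|^{q'}\le C+C\sum_ke^{-2^k/(4R)}\le C\ln R.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T1}$]
Let $v=u$ where $|u|\le1$, and $v=0$ elsewhere. By~\eqref{2.1}, \eqref{1.4}, and the convexity of $g$,
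$$
|v|^q+|u-v|\le Cg(|u|).
$$
Put $K=B_2\setminus B_1$ and $v_R(x)=R^{m/(q-1)}v(Rx)$. By~\eqref{3.1}, the functions $v_R$, $R\ge1$, are bounded in $L^q(K)$.

Take $\zeta\in C_0^\infty(B_2)$ with $\zeta\ge0$ and $\zeta=1$ on $B_1$, and test~\eqref{1.2} with $\zeta(x/R)\varphi_\gamma(x)$. Since $P(\partial)\varphi_\gamma=0$, we get
$$
I_\gamma(R):=\int_{B_R}g(|u|)\varphi_\gamma
\le C\sum_{j<m}R^{j-m}\int_{B_{2R}\setminus B_R}|u||\nabla^j\varphi_\gamma|.
$$
The contribution of $u-v$ is $o(R^{\beta-1})=o(1)$ by~\eqref{3.1} and~\eqref{3.3}. Rescaling the rest, we arrive at
\begin{equation}
I_\gamma(R)\le CR^{\beta-\gamma}\sum_{j<m}\int_K|v_R||\nabla^j\varphi_{\gamma,R}|+o(1),\qquad R\to\infty.
\label{3.4}
\end{equation}

{\it Case {\rm(A)}.} Take $\gamma=\beta$, and let $\varphi_\infty\ge0$ be the limit in Lemma~\ref{L3.4}. By~\eqref{3.4}, $I_\beta(R)$ is bounded. Hence
$$
\int_K|v_R|^q\varphi_{\beta,R}=\int_{B_{2R}\setminus B_R}|v|^q\varphi_\beta\to0.
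$$
Choose a sequence $R\to\infty$ along which $|v_R|$ converges weakly in $L^q(K)$ to some $V\ge0$. The last relation and H\"older's inequality give $\int_KV\varphi_\infty=0$, so $V=0$ almost everywhere on $\{\varphi_\infty>0\}$. On the other hand, $\nabla^j\varphi_\infty=0$ almost everywhere on $\{\varphi_\infty=0\}$ for $j<m$, because $\varphi_\infty\in W^{m-1,q'}(B_2)$. Thus the right-hand side of~\eqref{3.4} tends to zero along the sequence. Since $\varphi_\beta>0$, the solution is trivial.

{\it Case {\rm(B)}.} Suppose that $u$ is non-trivial, and fix $\gamma\in(\beta,1)$. Then $I_\gamma(R)\ge c$ for large $R$. By~\eqref{3.4} and Lemma~\ref{L3.4}, $\|v_R\|_{L^q(K)}\ge c$ for large $R$. In view of~\eqref{3.2}, each distant dyadic annulus contributes at least $c$ to $I_\beta$, so $I_\beta(R)\ge c\ln R$. But~\eqref{3.4} with $\gamma=\beta$ gives $I_\beta(R)\le C(\ln R)^{1/q'}$. This is a contradiction.
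\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T2}$]
For $q\le q_*$, apply Theorem~\ref{T1}.

Let $q>q_*$. We may assume that $P_0(\xi')=P(\xi',0)$ is elliptic on $\R^N$, $N=n-1>m$. Then $P_0(\partial)$ has a real fundamental solution $E$ with $|E(x')|\le C|x'|^{m-N}$. Put
$$
F(x')=(1+|x'|^2)^{-q(N-m)/2}.
$$
Since $q(N-m)>N$, the function $w=E*F$ satisfies $|w|\le C(1+|x'|)^{m-N}$. Therefore $P_0(\partial)w=F\ge c|w|^q$. For small $\varepsilon>0$, the function $u(x)=\varepsilon w(x')$ is a non-trivial solution.
\end{proof}

\section{Proof of Theorems~\ref{T3}--\ref{T5}}\label{S4}

In this section $1<p<1+2m/n$. Constants may depend on $A$, $p$, $\lambda$, and $f$, but not on $\varepsilon$ unless this is indicated. Put
$$
S(t)=e^{-itA(D)},\qquad\sigma=n-\frac m{p-1},\qquad\nu=\frac n2-\sigma>0.
$$

We first recall the linear estimates. Let $\Delta_N$ be the Littlewood-Paley projection to frequencies $|\xi|\approx N$. By stationary phase, the kernel of $S(t)\Delta_N$ is bounded by $CN^n(1+|t|N^m)^{-n/2}$. Interpolation with Plancherel's theorem and Bernstein's inequality give
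$$
\|S(t)\Delta_NF\|_\ell\le CN^{n(1/r-1/\ell)}(1+|t|N^m)^{-n(1/2-1/\ell)}\|F\|_r
$$
for $1\le r\le\ell'\le2$. Summing over dyadic $N$, we obtain
\begin{equation}
\|S(t)F\|_\ell\le C|t|^{-\frac nm(\frac1r-\frac1\ell)}\|F\|_r
\quad\mbox{if}\quad
0<\frac1r-\frac1\ell<m\Big(\frac12-\frac1\ell\Big).
\label{4.1}
\end{equation}
For $m=2$ the same bound holds with $r=\ell'$, by the explicit formula for the kernel.

In particular, $\|S(t)\|_{1\to\infty}\le C|t|^{-n/m}$. So the Strichartz estimates~\cite{KT} hold for the pair $(\rho,p+1)$, where $\rho=2m(p+1)/(n(p-1))$. Tsutsumi's contraction argument~\cite{Tsutsumi} then gives a unique maximal solution
$$
u\in C([0,T^*);L^2)\cap L^\rho_{loc}([0,T^*);L^{p+1})
$$
of the Duhamel equation, with $\|u(t)\|_2\to\infty$ as $t\to T^*$ if $T^*<\infty$. It also shows that, if $\varepsilon T^{\nu/m}$ is sufficiently small, then $T^*>T$ and
\begin{equation}
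\|u(T)-\varepsilon S(T)f\|_2\le C\varepsilon(\varepsilon T^{\nu/m})^{p-1}.
\label{4.2}
\end{equation}

If $u$ is global, then for all $\theta\in C_0^\infty([0,\infty)\times\R^n)$
\begin{equation}
\lambda\iint|u|^p\bar\theta
=\iint u\,\overline{(i\partial_t-A(D))\theta}-i\varepsilon\int f\,\bar\theta(0,\cdot).
\label{4.3}
\end{equation}
Put $W_R(x)=(1+|x|/R)^{-n-1}$.

\begin{Lemma}\label{L4.1}
Let $f\in L^1\cap L^2$, and let $u$ be global. Then for all $x_0\in\R^n$ and $R\ge2$
\begin{equation}
\int_0^{R^m}\!\!\int_{B_R^{x_0}}|u|^p\le C(\varepsilon+R^\sigma),
\qquad
\int_0^{2R}\!\!\int|u|^pW_R\le C(\varepsilon+R^\sigma).
\label{4.4}
\end{equation}
\end{Lemma}

\begin{proof}
In~\eqref{4.3}, take for $\theta$ a high power of a cut-off function of $(t/R^m,(x-x_0)/R)$. Young's inequality gives
$$
\iint|u|^p\theta\le C\varepsilon+C\iint|(i\partial_t-A(D))\theta|^{p'}\theta^{1-p'}
\le C\varepsilon+CR^{n+m-mp'}.
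$$
This is the first estimate, since $n+m-mp'=\sigma$. The second follows by covering $\R^n$ with a lattice of balls of radius $R$, because $2R\le R^m$.
\end{proof}

The next lemma is the main step. It shows that a global solution with small data cannot get rid of the wave that it emits.

\begin{Lemma}\label{L4.2}
Let $0\ne f\in L^1\cap L^2$. There is $\varepsilon_0>0$ with the following property. If $0<\varepsilon<\varepsilon_0$ and $u$ is global, then for all sufficiently large $R$
\begin{equation}
\int_R^{2R}\!\!\int|u|^pW_R\ge c\,\varepsilon^pR^{n+1-np/2}.
\label{4.5}
\end{equation}
\end{Lemma}

\begin{proof}
Choose $\psi_0$ with $\widehat{\psi_0}\in C_0^\infty(\R^n\setminus\{0\})$ and $\int f\overline{\psi_0}=1$. Put $\psi(t)=S(t)\psi_0$. Stationary phase for $|x|\le Ct$ and integration by parts for $|x|\ge Ct$ yield
\begin{equation}
|\psi(t,x)|\le Ct^{-n/2}W_t(x),\qquad t\ge1.
\label{4.6}
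\end{equation}
Let $J(t)=\int u(t)\overline{\psi(t)}\,dx$ and $T=\varepsilon^{-3/(2\nu)}$. Since $m\ge2$, we have $\varepsilon T^{\nu/m}\to0$ as $\varepsilon\to0$. Hence~\eqref{4.2} implies
$$
J(T)=\varepsilon+o(\varepsilon).
$$

For $t\ge T$, Duhamel's formula gives
$$
J(t)-J(T)=-i\lambda\int_T^t\!\!\int|u|^p\bar\psi.
$$
Split the time integral into the intervals $[R,2R]$ with $R=2^kT$, $k\ge0$. By~\eqref{4.4} and~\eqref{4.6},
$$
|J(t)-J(T)|\le C\sum_{R=2^kT}R^{-n/2}(\varepsilon+R^\sigma)
\le C\varepsilon T^{-n/2}+CT^{-\nu}=o(\varepsilon),
$$
uniformly in $t$. Thus, for small $\varepsilon$, we have $|J(t)|\ge\varepsilon/2$ for all $t\ge T$.

By~\eqref{4.6} and H\"older's inequality,
$$
\frac\varepsilon2\le Ct^{-n/2+n/p'}\Big(\int|u(t)|^pW_t\,dx\Big)^{1/p}.
$$
That is, $\int|u(t)|^pW_t\,dx\ge c\,\varepsilon^pt^{n-np/2}$. Integration over $[R,2R]$ with $R\ge T$ gives~\eqref{4.5}.
\end{proof}

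\begin{proof}[Proof of Theorem~$\ref{T3}$]
Suppose that $0<\varepsilon<\varepsilon_0$ and $u$ is global. By~\eqref{4.4} and~\eqref{4.5},
$$
\varepsilon^pR^{n+1-np/2}\le C(\varepsilon+R^\sigma)
$$
for all large $R$. The condition $p<p_*$ says precisely that $n+1-np/2>\sigma$. Since $m\le n+2$, we also have $p_*\le2+2/n$, so $n+1-np/2>0$. Letting $R\to\infty$, we reach a contradiction.
\end{proof}

At the critical exponent, the two bounds have the same order. As for the wave equation~\cite{Zhou,ISW}, we gain a logarithm from a self-similar solution of the linear equation. That solution is now complex, and we need its real part to be positive.

\begin{Lemma}\label{L4.3}
Let $m=2$, $n\le5$, and $p=p_*$. There is a smooth solution $\Phi$ of $i\Phi_t+\Delta\Phi=0$ in $(0,\infty)\times\R^n$ such that
\begin{gather*}
c(t+|x|^2)^{-\sigma/2}\le\re\Phi\le|\Phi|\le C(t+|x|^2)^{-\sigma/2},\\
|\nabla_x\Phi|\le C|x|^{-\sigma-1}(|x|^2/t)^{1/p'}.
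\end{gather*}
\end{Lemma}

\begin{proof}
The equation for $p_*$ gives $\nu=1/p$. Put
$$
a=\frac\sigma2=\frac n4-\frac1{2p}>0,\qquad b=\frac n4+\frac1{2p},
$$
and consider Kummer's integral
$$
M(y)=\int_0^1\tau^{a-1}(1-\tau)^{b-1}e^{iy\tau}\,d\tau,\qquad y\ge0.
$$
Integrating the derivative of $\tau^a(1-\tau)^be^{iy\tau}$ over $(0,1)$, we find
$$
yM''+(n/2-iy)M'-iaM=0.
$$
Hence $\Phi=z\,t^{-a}M(|x|^2/(4t))$ solves the Schr\"odinger equation for every constant $z$.

For $y>0$, deforming the path into two vertical rays gives $M=M_1+M_2$, where
\begin{align*}
M_1&=e^{i\pi a/2}\int_0^\infty s^{a-1}(1-is)^{b-1}e^{-ys}\,ds,\\
M_2&=e^{iy-i\pi b/2}\int_0^\infty s^{b-1}(1+is)^{a-1}e^{-ys}\,ds.
\end{align*}
Since $a<b<a+1$, it follows that
\begin{equation}
\lim_{y\to\infty}y^aM(y)=\Gamma(a)e^{i\pi a/2},\qquad|M'(y)|\le C(1+y)^{-b}.
\label{4.7}
\end{equation}
These relations give the upper bounds for $\Phi$ and $\nabla_x\Phi$, because $b-a=1/p$. For the lower bound, it suffices to find $z$ such that
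\begin{equation}
\re z>0,\qquad\re(ze^{i\pi a/2})>0,\qquad\re(zM(y))>0\quad\mbox{for all }y>0.
\label{4.8}
\end{equation}

Write $s=\cot\vartheta$ with $0<\vartheta<\pi/2$, and let $d\mu_y=s^{a-1}(1+s^2)^{(b-1)/2}e^{-ys}\,ds$. Then
$$
M_1=e^{i\pi a/2}\int e^{i(1-b)(\pi/2-\vartheta)}\,d\mu_y,
\qquad
|M_2|\le\int(\cos\vartheta)^{1/p}\,d\mu_y.
$$

{\it Let $2\le n\le5$.} For $n=2,3,4,5$, the numbers $(b-1)^2$ are at most $0.09$, $0$, $0.08$, $0.31$, while $1/p>0.41$. So $(b-1)^2<1/p$. Take $z=e^{-i\pi(1+a-b)/2}$. The first two conditions in~\eqref{4.8} hold, and
$$
\re(zM)\ge\int\big[\cos((b-1)\vartheta)-(\cos\vartheta)^{1/p}\big]\,d\mu_y.
$$
For $0\le k\le1$, integration of $\tan k\vartheta\le k\tan\vartheta$ gives $\cos k\vartheta\ge(\cos\vartheta)^{k^2}$. With $k=|b-1|$, this shows that the integrand is positive.

{\it Let $n=1$.} Now $a+b=1/2$ and $a<1/8$, since $p<4$. Take $z=e^{-i\pi a/2-i\pi(1-b)/4}$. The first two conditions in~\eqref{4.8} hold again, and
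$$
\re(zM_1)\ge\cos(\pi/4)\int d\mu_y.
$$
As functions of $s$, $(\cos\vartheta)^{1/p}$ increases and $e^{-ys}$ decreases. Chebyshev's integral inequality therefore gives
$$
\frac{|M_2|}{\int d\mu_y}
\le\frac{\int(\cos\vartheta)^{1/p}\,d\mu_0}{\int d\mu_0}
=\frac{B(b/2,1/4)}{B(a/2,1/4)}
\le\frac ab+2a<\frac7{12}.
$$
Here $B$ is the beta function, and we used $1/x\le B(x,1/4)\le1/x+4$. As $7/12<\cos(\pi/4)$, the third condition in~\eqref{4.8} follows.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T4}$]
Fix $\varepsilon\in(0,\varepsilon_0)$ and suppose that $u$ is global. In this proof, constants may depend on $\varepsilon$. Put
$$
Y(L)=\int_0^{L^2}\!\!\int_{B_L}|u|^p\,\re\Phi(t+1,x)\,dx\,dt.
$$

We first bound $Y$ from below. For $p=p_*$ we have $n+1-np/2=\sigma>0$. Summing the first estimate in~\eqref{4.4} over distant balls, we get
$$
\int_R^{2R}\!\!\int_{|x|>\Lambda R}|u|^pW_R\le C\Lambda^{-1}R^\sigma,\qquad\Lambda\ge2.
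$$
Together with~\eqref{4.5}, this shows that for some fixed $\Lambda$ and all large $R$
$$
\int_R^{2R}\!\!\int_{B_{\Lambda R}}|u|^p\ge cR^\sigma.
$$
On this set $\re\Phi(t+1,x)\ge cR^{-\sigma}$. For $R=2^k$ the sets are disjoint, and $\re\Phi>0$ everywhere. Hence
\begin{equation}
Y(L)\ge c\ln L\quad\mbox{for large }L.
\label{4.9}
\end{equation}

For the upper bound, take
$$
\theta=\Phi(t+1,x)\,\zeta(t/L^2)\,\zeta(|x|/L)
$$
in~\eqref{4.3}, where $\zeta\ge0$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. The function $(i\partial_t+\Delta)\theta$ is supported in $Q=[0,2L^2]\times\overline{B_{2L}}$ and vanishes where $t<L^2$ and $|x|<L$. By Lemma~\ref{L4.3},
$$
|(i\partial_t+\Delta)\theta|\le CL^{-\sigma-2}\Big(\frac{L^2}{t+1}\Big)^{1/p'}\quad\mbox{in }Q.
$$
Consequently,
$$
\|(i\partial_t+\Delta)\theta\|_{L^{p'}(Q)}\le CL^{-\sigma-2+(n+2)/p'}(\ln L)^{1/p'}=CL^{-\sigma/p}(\ln L)^{1/p'},
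$$
since $n+2-\sigma=2p'$. Also, $\|u\|_{L^p(Q)}\le CL^{\sigma/p}$ by~\eqref{4.4}. The last term in~\eqref{4.3} is bounded, because $f\in L^1$. Dividing~\eqref{4.3} by $\lambda$ and taking the real part, we obtain
$$
Y(L)\le C+C(\ln L)^{1/p'}.
$$
This contradicts~\eqref{4.9}.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T5}$]
If $m=2$, put $s=p+1$. If $m>2$, choose $s$ with
$$
\max\Big\{p,\ \frac{2(p-1+m)}m\Big\}<s<\min\Big\{p+1,\ \frac{np(p-1)}m\Big\}.
$$
This interval is non-empty because $p>1+m/n$ and $p>p_*$. In both cases the number $d=n(p-1)/(ms)$ satisfies $1/p<d<1$.

For $\ell\in\{s,p+1\}$, define $r$ by $1/r=1/\ell+(p-1)/s$. Then $1\le r\le\ell'$, and~\eqref{4.1}, or its analogue for $m=2$, gives
$$
\|S(t)F\|_\ell\le Ct^{-d}\|F\|_r.
$$
Since $f$ is a Schwartz function, $\|S(t)f\|_\ell\le C(1+t)^{-d}$. By H\"older's inequality,
$$
\big\||u|^p-|w|^p\big\|_r\le C(\|u\|_s+\|w\|_s)^{p-1}\|u-w\|_\ell.
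$$
Finally, $d<1<dp$ implies
$$
\int_0^t(t-\tau)^{-d}(1+\tau)^{-dp}\,d\tau\le C(1+t)^{-d}.
$$
Thus, for small $\varepsilon$, the Duhamel map is a contraction on a ball of radius $C\varepsilon$ in the norm
$$
\sup_{t>0}\,(1+t)^d(\|u(t)\|_s+\|u(t)\|_{p+1}).
$$
Its fixed point is bounded in $L^{p+1}$, so it belongs to $C([0,\infty);L^2)$ by the Strichartz estimates. By uniqueness it is the solution of~\eqref{1.3}, which is therefore global.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Keller}
J.B.~Keller, On solutions of $\Delta u=f(u)$, Comm. Pure Appl. Math. 10 (1957) 503--510.

\bibitem{Osserman}
R.~Osserman, On the inequality $\Delta u\ge f(u)$, Pacific J. Math. 7 (1957) 1641--1647.

\bibitem{KS}
A.A.~Kon'kov, A.E.~Shishkov, Generalization of the Keller-Osserman theorem for higher order differential inequalities, Nonlinearity 32 (2019) 3012--3022.

\bibitem{MP}
E.~Mitidieri, S.I.~Pohozaev, A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities, Proc. Steklov Inst. Math. 234 (2001).

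\bibitem{GMP}
V.A.~Galaktionov, E.L.~Mitidieri, S.I.~Pohozaev, Blow-up for higher-order parabolic, hyperbolic, dispersion and Schr\"odinger equations, CRC Press, Boca Raton, FL, 2014.

\bibitem{IW}
M.~Ikeda, Y.~Wakasugi, Small-data blow-up of $L^2$-solution for the nonlinear Schr\"odinger equation without gauge invariance, Differential Integral Equations 26 (2013) 1275--1285.

\bibitem{Kato}
T.~Kato, Blow-up of solutions of some nonlinear hyperbolic equations, Comm. Pure Appl. Math. 33 (1980) 501--505.

\bibitem{PV}
S.~Pohozaev, L.~V\'eron, Blow-up results for nonlinear hyperbolic inequalities, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 29 (2000) 393--420.

\bibitem{John}
F.~John, Blow-up of solutions of nonlinear wave equations in three space dimensions, Manuscripta Math. 28 (1979) 235--268.

\bibitem{Glassey}
R.T.~Glassey, Existence in the large for $\Box u=F(u)$ in two space dimensions, Math. Z. 178 (1981) 233--261.

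\bibitem{Sideris}
T.C.~Sideris, Nonexistence of global solutions to semilinear wave equations in high dimensions, J. Differential Equations 52 (1984) 378--406.

\bibitem{YZ}
B.T.~Yordanov, Q.S.~Zhang, Finite time blow up for critical wave equations in high dimensions, J. Funct. Anal. 231 (2006) 361--374.

\bibitem{Zhou}
Y.~Zhou, Blow up of solutions to semilinear wave equations with critical exponent in high dimensions, Chin. Ann. Math. Ser. B 28 (2007) 205--212.

\bibitem{Strauss}
W.A.~Strauss, Nonlinear scattering theory at low energy, J. Funct. Anal. 41 (1981) 110--133.

\bibitem{II}
M.~Ikeda, T.~Inui, Small data blow-up of $L^2$ or $H^1$-solution for the semilinear Schr\"odinger equation without gauge invariance, J. Evol. Equ. 15 (2015) 571--581.

\bibitem{MS}
H.~Miyazaki, M.~Sobajima, Threshold for the existence of scattering states for nonlinear Schr\"odinger equations without gauge invariance, preprint.

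\bibitem{GH}
J.~Ginibre, N.~Hayashi, Almost global existence of small solutions to quadratic nonlinear Schr\"odinger equations in three space dimensions, Math. Z. 219 (1995) 119--140.

\bibitem{ISW}
M.~Ikeda, M.~Sobajima, K.~Wakasa, Blow-up phenomena of semilinear wave equations and their weakly coupled systems, J. Differential Equations 267 (2019) 5165--5201.

\bibitem{SSS}
A.~Seeger, C.D.~Sogge, E.M.~Stein, Regularity properties of Fourier integral operators, Ann. of Math. 134 (1991) 231--251.

\bibitem{KT}
M.~Keel, T.~Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998) 955--980.

\bibitem{Tsutsumi}
Y.~Tsutsumi, $L^2$-solutions for nonlinear Schr\"odinger equations and nonlinear groups, Funkcial. Ekvac. 30 (1987) 115--125.

\end{thebibliography}
\end{document}
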